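# Steady transonic accretion onto a moving mass and onto a Kerr black hole

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct steady classical solutions of the three-dimensional Euler system in which a gas, uniform and subsonic at infinity, reaches the speed of sound on a closed surface and falls onto a gravitating body. In Newtonian gravity this solves the Bondi–Hoyle accretion problem at small Mach number for every adiabatic exponent $1<\gamma<5/3$. We also prove that slow motion of the body increases the accretion rate, whereas Bondi's interpolation formula predicts a decrease. On a Kerr spacetime we obtain flows that are regular across the event horizon in three regimes: slow rotation at any temperature, any spin $|a|\le M$ for a cold gas, and any subextremal spin and any velocity for a nearly stiff fluid. The proofs rest on a multiplier estimate for an equation of Keldysh type in an exterior domain.

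*Keywords:* Bondi–Hoyle accretion, Kerr metric, smooth transonic flow, equation of mixed type, sonic surface.

*MSC:* 35M10, 35Q31, 76H05, 83C57.

## 1. Introduction and main theorems

### 1.1. Introduction

The steady Euler system with a central attraction,
$$
\operatorname{div}(\rho\mathbf u)=0,\qquad \rho(\mathbf u\cdot\nabla)\mathbf u+\nabla(\rho^\gamma/\gamma)=-M\rho\,\frac{x}{|x|^3},\tag{1.1}
$$
governs a gas around a body of mass $M$, seen from the body. Here $\rho$ is the density, $\mathbf u$ is the velocity, and $1<\gamma<5/3$. The enthalpy is $h=\rho^{\gamma-1}/(\gamma-1)$ and the sound speed is $c=\rho^{(\gamma-1)/2}$. The flow is subsonic, sonic or supersonic according as the Mach number $\mathcal M=|\mathbf u|/c$ is below, equal to or above $1$.

Far from the body the gas has constant density $\rho_\infty$ and constant velocity $V\in\mathbb R^3$. Write $x=r\omega$ with $\omega\in S^2$. Then $\mathbf u=\nabla\varphi$ solves (1.1) if
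$$
\operatorname{div}(\rho\nabla\varphi)=0,\qquad \tfrac12|\nabla\varphi|^2+h-\frac Mr=\tfrac12|V|^2+h_\infty.\tag{1.2}
$$

When the body is a black hole, we treat the gas as a test fluid on the Kerr spacetime with $|a|\le M$. In ingoing coordinates $(t,r,\omega)$ the volume form is $\Sigma\,dt\,dr\,d\omega$, and
$$
\Sigma g^{-1}=-(\Sigma+2Mr)\partial_t^2+4Mr\,\partial_t\partial_r+\Delta\partial_r^2+2a\,\partial_rZ+g_{S^2}^{-1}.
$$
Here $\Sigma=r^2+a^2\omega_3^2$, $\Delta=r^2-2Mr+a^2$, and $Z$ is the rotation field $e_3\times\omega$. The zeros of $\Delta$ are $r_\pm=M\pm\sqrt{M^2-a^2}$, and $r=r_+$ is the event horizon.

The equation of state is a smooth increasing function $h(\rho)$, with $c^2=d\log h/d\log\rho$. The isentropic Euler system reads $\nabla_\mu(\rho u^\mu)=0$, $\iota_u d(hu^\flat)=0$. It is solved by $hu^\flat=B(-dt+d\varphi)$, with $B=h_\infty(1-|V|^2)^{-1/2}$, provided that
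$$
\begin{aligned}
&\partial_r\big(N[\Delta\varphi_r+aZ\varphi-2Mr]\big)+\operatorname{div}_\omega\big(N[\nabla_\omega\varphi+a\varphi_rZ]\big)=0,\qquad N=\rho/h,\\
&\Sigma\,(h^2/B^2-1)=2Mr+4Mr\varphi_r-\Delta\varphi_r^2-2a\varphi_rZ\varphi-|\nabla_\omega\varphi|^2 .
\end{aligned}\tag{1.3}
$$
In this setting the Mach number is defined by
$$
c^2\mathcal M^2=1-(1-2Mr/\Sigma)\,h^2/B^2 .\tag{1.4}
$$
Outside the ergoregion, the right side is the squared speed measured by static observers.

Our aim is to find solutions of (1.2) and (1.3), without spherical symmetry, that accelerate smoothly from the subsonic state at infinity to a supersonic infall.

The problem goes back to Hoyle and Lyttleton [12] and to Bondi and Hoyle [7]. Bondi [6] solved it for $V=0$ and proposed the interpolation $\dot m\propto(c_\infty^2+|V|^2)^{-3/2}$ for the accretion rate of a moving body. Michel [18] solved the case $a=0$, $V=0$ of (1.3); see [8] for general equations of state and [19] for linear stability. Petrich, Shapiro and Teukolsky [21] found explicit solutions on Kerr for the stiff fluid $c\equiv1$, for which (1.3) is linear.

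For other fluids, Beskin and Pidoprygora [5] computed the leading corrections for a slowly moving or slowly rotating hole (see also [4]). Pariev [20] did so for a rapidly rotating hole in a cold gas. These expansions are formal. Foglizzo and Ruffert [10] derived properties that a steady flow must have if it exists, and proposed another interpolation formula. Simulations appear in [1, 22, 23], and [1] describes the effect of spin at arbitrary temperature as an open problem. We know of no previous existence theorem for these flows when $c<1$ and spherical symmetry is broken by motion or spin.

The obstacle is that the equations change type, from elliptic far away to hyperbolic near the body. Smooth transonic flows have been constructed in bounded nozzles by Kuz'min [14], Wang and Xin [25], Weng and Xin [26, 27], and Bae, Duan and Xie [2].

Our starting point is the mechanism that [2], following [14], uses for the Euler–Poisson system. Acceleration through the sonic interface makes a streamwise derivative a coercive multiplier, and each streamwise differentiation of the equation improves the sign. We also take from these works the device of extending the coefficients past the supersonic end. The same sign appears in relativity as the red-shift effect [9, 24].

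Three further steps are needed here. We add a zeroth-order term to the multiplier, so that it is coercive on the whole unbounded subsonic region. We follow the flow through a supersonic region whose radii have an arbitrarily large ratio. Finally, we bound the dipole mode well enough to decide whether motion raises or lowers the accretion rate.

We first recall the spherical flows. For $a=0$ and $V=0$, the inward radial velocity $U$ (equal to $-u^r$ in the relativistic case) satisfies
$$
r^2\rho U=j,\qquad \tfrac12U^2+\mathcal W(\rho)=M/r.\tag{1.5}
$$
Here $\mathcal W=h-h_\infty$ for (1.2), and $\mathcal W=\frac12(1-h_\infty^2/h^2)$ for (1.3). In both cases $\mathcal M^2=U^2/(\rho\mathcal W')$. In the relativistic case we assume:

**(E)** $0<c<1$, and $h^2-h_\infty^2(1+3c^2)$ has exactly one zero in $\{\rho>\rho_\infty\}$, which is simple.

This holds at every $\rho_\infty$ for the polytropes $h=1+\rho^{\gamma-1}$ with $1<\gamma\le2$, and for $h=\rho^{c^2}$ with constant $c\in(0,1)$. Indeed, the function in (E) is then convex in $h$, negative at $h_\infty$, and unbounded above.

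**Lemma 1.1** (Bondi, Michel). *There are $j>0$, $r_s>0$ and a solution of (1.5), with potential $\bar\varphi$, such that:*

1. *$\bar\rho$ and $\bar\varphi_r$ are smooth functions of $1/r\in[0,\infty)$, equal to $\rho_\infty$ and $0$ at $1/r=0$, and $\bar\rho'(r)<0$;*
2. *$1-\bar{\mathcal M}^2$ has the sign of $r-r_s$ and a positive derivative at $r_s$, and $U(r_s)^2=M/(2r_s)$;*
3. *$r\mathcal W(\bar\rho)\to0$ as $r\to0$.*

*Proof.* With $\xi=(2rU^2/M)^{1/3}$, system (1.5) becomes
$$
\frac1r=\Big(\frac M{2j^2}\Big)^{1/3}\rho^{2/3}\xi,\qquad \xi-\frac{\xi^4}4=\Big(\frac{2j^2}{M^4}\Big)^{1/3}\rho^{-2/3}\mathcal W(\rho).
$$
The function $\rho^{-2/3}\mathcal W$ vanishes at $\rho_\infty$ and at $\infty$. Its derivative is a positive multiple of $(\gamma-\frac53)h+\frac23h_\infty$ in the Newtonian case, and of $h_\infty^2(1+3c^2)-h^2$ in the relativistic case. So its only critical point is a nondegenerate maximum.

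Choose $j$ so that both sides of the second equation have maximum $3/4$. Subtracting from $3/4$ and taking signed square roots gives an increasing diffeomorphism $\rho\mapsto\xi$ from $[\rho_\infty,\infty)$ onto $[0,4^{1/3})$. Hence $\rho\mapsto1/r$ is an increasing diffeomorphism onto $[0,\infty)$.

In the Newtonian case $\bar\varphi_r=-U$. In the relativistic case, with $v=hU/h_\infty$, the function $\bar\varphi_r$ is given by the compatible formulas
$$
(1-2M/r)\bar\varphi_r=2M/r-v,\qquad (2M/r+v)\bar\varphi_r=h^2/h_\infty^2-1-2M/r .
$$
This proves (1). Differentiating (1.5) gives $-r\bar\rho'\,\mathcal W'(1-\bar{\mathcal M}^2)=M(1-\xi^3)/r$, so (2) holds with $r_s$ defined by $\xi=1$. Finally, $r\mathcal W=M(1-\xi^3/4)$, which gives (3). ∎

### 1.2. Main theorems

Fix an integer $\ell\ge2$. All constants below may depend on $\ell$.

**Problem 1.** Given $\rho_\infty>0$, $V\in\mathbb R^3$ and $r_*>0$, find a solution $\varphi\in C^\ell(\{r\ge r_*\})$ of (1.2) or (1.3), with $\rho>0$, such that:

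1. $\nabla\varphi\to V$ as $r\to\infty$;
2. the radial velocity is negative on $r=r_*$;
3. there is $\mathfrak f\in C^{\ell-1}(S^2)$, with $\mathfrak f>r_*$, such that $1-\mathcal M$ has the sign of $r-\mathfrak f(\omega)$.

For a black hole we require $r_*<r_+$. No boundary data are prescribed on $r=r_*$. We call $r=\mathfrak f(\omega)$ the *sonic surface*. The *accretion rate* $\dot m$ is the inward flux of rest mass through any sphere, and $\dot m_0$ denotes its value for the flow of Lemma 1.1.

**Theorem 1** (moving mass). *Let $1<\gamma<5/3$. There are $\varepsilon_0,C>0$, depending only on $\gamma$, with the following property. If $0<r_*\le r_s/2$ and*
$$
\mathcal M_\infty:=|V|/c_\infty\le\varepsilon_0\,(r_*/r_s)^{1/2},
$$
*then Problem 1 for (1.2) has a solution, and $\|\mathfrak f/r_s-1\|_{C^1}\le C\mathcal M_\infty$. Its accretion rate is*
$$
\dot m=\dot m_0\big(1+K_\gamma\mathcal M_\infty^2+O(\mathcal M_\infty^3)\big),\qquad \frac{5-3\gamma}{22}<K_\gamma<\frac{5-3\gamma}4 .\tag{1.6}
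$$

**Theorem 2** (Kerr black hole). *Problem 1 for (1.3) has a solution in each of the following cases, for every direction of $V$.*

**(i) Any temperature.** *Condition (E) holds, $r_*=M/2$, and $|a|/M+|V|\le\varepsilon_0$. Here $\varepsilon_0>0$ depends on the equation of state and on $\rho_\infty$. If moreover $V=0$, then*
$$
\dot m=\dot m_0\Big(1-\frac{2Ma^2}{r_s^3}+O(a^4/M^4)\Big).\tag{1.7}
$$

**(ii) Any spin.** *$h=1+\rho^{\gamma-1}$ with $1<\gamma<5/3$, $|a|\le M$, $r_*=M/2$, $c_\infty\le\varepsilon_0$ and $|V|\le\varepsilon_0c_\infty^2$. Here $\varepsilon_0>0$ depends only on $\gamma$.*

**(iii) Any subextremal spin and any velocity.** *$|a|<M$, $|V|<1$, and $h=\rho^{c^2}$ with constant $c\in[1-\varepsilon_0,1)$. Here $\varepsilon_0>0$ and $r_*<r_+$ depend on $(M,a,V)$.*

**Remark 1.2.** Normalized to equal $\dot m_0$ at $V=0$, Bondi's formula would give $K_\gamma=-3/2$, so it has the wrong sign. The formula of [10] would give $K_\gamma=(5-3\gamma)/4$, which is strictly too large. As $\gamma\to5/3$ we get $K_\gamma\to0$, in line with the constant rate observed at $\gamma=5/3$ in [22]. The reduction of the rate by spin was derived formally in [5]; see [4].

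**Remark 1.3.** The solutions are locally unique in the sense of Theorem 3(c) below, and inside the sphere $r=r_0$ of that theorem they are determined by their Cauchy data. Every case has a small parameter. We do not treat supersonic motion, or a general hot gas around a rapidly rotating hole. The factor $(r_*/r_s)^{1/2}$ matches the known linear growth of non-radial perturbations in supersonic infall [15], but we do not prove that it is necessary.

All these flows come from one perturbation theorem for an equation
$$
\operatorname{div}A(x,\nabla\varphi;\lambda)=0\quad\text{in }\{r\ge\underline r\},\qquad \nabla\varphi\to V(\lambda)\text{ as }r\to\infty.\tag{1.8}
$$
The parameter $\lambda$ lies near $0$ in a Euclidean space, and $V(\lambda)$ is smooth. We call a function *regular* if it is smooth in $(1/r,\omega)\in[0,1/\underline r]\times S^2$ jointly with its other arguments.

**Condition 1.4.**

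1. For $\lambda=0$, (1.8) has a solution $\bar\varphi$ with regular gradient.
2. $A(x,\mathbf p;\lambda)$ is regular for small $|\mathbf p-\nabla\bar\varphi|+|\lambda|$, and is independent of $\omega$ at $1/r=0$.
3. The linearization has the form
$$
r^2\operatorname{div}\big(A_{\mathbf p}(x,\nabla\bar\varphi;0)\nabla v\big)=\partial_r(r^2k\,\partial_rv)+2a_0Z\partial_rv+b\,\Delta_\omega v .
$$
Here $a_0$ is a constant, $k(r)$ and $b(r)$ are regular, $b>0$, and $k(\infty)=b(\infty)>0$. For some $r_s>\underline r$ we have $k(r_s)=0<k'(r_s)$ and $k>0$ on $(r_s,\infty)$.
4. Either $a_0=0$, or else $b\equiv1$ and $k'\ge0$.

Put $[\psi]=\sup_{r\ge r_0}(|\nabla\psi|+r|\nabla^2\psi|)$, with $r_0$ as in the next theorem.

**Theorem 3.** *Assume Condition 1.4 and let $m\ge4$ be an integer. There are $r_0\in(\underline r,r_s)$ and $\varepsilon_1,C>0$ such that, for all small $\lambda$, (1.8) has a solution $\varphi^\lambda$ in $\{r\ge r_0\}$ which is of class $H^{m+1}$ on bounded sets and has the following properties.*

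*(a) $[\varphi^\lambda-\bar\varphi]\le C|\lambda|$ and $|\nabla\varphi^\lambda-V(\lambda)|\le C/r$.*

*(b) In $H^m$ of any bounded set, $\varphi^\lambda$ is Lipschitz in $\lambda$ and $\varphi^\lambda=\bar\varphi+\psi_\lambda+O(|\lambda|^2)$. Here $\psi_\lambda$ is linear in $\lambda$, and $\nabla\psi_\lambda\to V'(0)\lambda$ at infinity.*

*(c) Every $C^2$ solution $\varphi$ of (1.8) in $\{r\ge r_0\}$ with $[\varphi-\bar\varphi]\le\varepsilon_1$ differs from $\varphi^\lambda$ by a constant.*

Sections 2–4 prove Theorem 3. Section 5 treats the supersonic region, and Section 6 deduces Theorems 1 and 2.

## 2. Preparations to prove Theorem 3

### 2.1. An approximate solution

**Lemma 2.1.** *There is a function $\phi_\lambda$, smooth in $(x,\lambda)$, with $\phi_0=0$ and with gradient homogeneous of degree $-1$, such that*
$$
\varphi_{\rm app}=\bar\varphi+(V(\lambda)-V(0))\cdot x+\phi_\lambda
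$$
*satisfies $\operatorname{div}A(x,\nabla\varphi_{\rm app};\lambda)=r^{-3}\mathcal E$, where $\mathcal E$ is regular and vanishes for $\lambda=0$.*

*Proof.* Without $\phi_\lambda$, the flux is regular and is constant at $1/r=0$. Its divergence is therefore $r^{-2}\mathcal E_0(1/r,\omega,\lambda)$, where $\mathcal E_0$ is regular and vanishes for $\lambda=0$.

Let $\mathbf a_\infty$ be the value of $A_{\mathbf p}$ at $1/r=0$ and $\mathbf p=V(\lambda)$. Its symmetric part is positive definite for small $\lambda$. Adding $\phi_\lambda$ changes the flux by $\mathbf a_\infty\nabla\phi_\lambda$ plus $r^{-2}$ times a regular field. So it suffices to solve
$$
\mathbf a_\infty:\nabla^2\phi_\lambda=-r^{-2}\mathcal E_0(0,\omega,\lambda).
$$
A linear change of variables, smooth in $\lambda$, turns this into Poisson's equation with source $r^{-2}f(\omega)$. A solution is $\bar f\log r+\Delta_\omega^{-1}(f-\bar f)$, where $\bar f$ is the mean of $f$. ∎

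### 2.2. The equation on a cylinder

Put $\varphi=\varphi_{\rm app}+v$. Then $\operatorname{div}A=A_{\mathbf p}:\nabla^2v+r^{-1}F(x,\nabla v,\lambda)$, where $F$ is regular and $F(x,0,\lambda)=r^{-2}\mathcal E$. By Taylor's formula, (1.8) becomes
$$
r^2a^{ij}\partial_{ij}v+r\,a^i\partial_iv=-r^{-1}\mathcal E .
$$
The coefficients are regular functions of $(x,\nabla v,\lambda)$. At $(\nabla v,\lambda)=0$ they are those of the operator in Condition 1.4(3).

Set
$$
s=\log(r/r_s),\qquad w=r^{1/2}v,\qquad D=\partial_s-\tfrac12,\qquad \alpha=a_0/r ,
$$
so that $\nabla v=r^{-3/2}(\omega Dw+\nabla_\omega w)$. Let $X_0=\partial_s$, and let $X_1,X_2,X_3$ be the rotation fields of $S^2$. The equation is now
$$
(\partial_s+\tfrac12)(kDw)+2\alpha ZDw+b\Delta_\omega w+Q[w,\lambda]w=f_\lambda:=-r^{-1/2}\mathcal E,\tag{2.1}
$$
where $Q=Q[w,\lambda]$ has the form
$$
Q=q^{ij}X_iX_j+q^iX_i+q,\qquad q^{ij}=q^{ji}.\tag{2.2}
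$$
Its coefficients are regular functions of $(x,\nabla v,\lambda)$ that vanish at $(\nabla v,\lambda)=0$. Until the end of Section 4, a prime on a coefficient means $d/ds$.

### 2.3. Extension of the coefficients

There are $\nu\ge\frac12$ and $c_0,\delta_0>0$ such that $k'>0$ on $[-\delta_0,0]$ and
$$
(j+\tfrac12)k'+\nu k\ge c_0\quad(0\le j\le m),\qquad \tfrac12b'+\nu b\ge c_0\qquad\text{on }[-\delta_0,\infty).\tag{2.3}
$$
Indeed, $k'$ and $b'$ are bounded and $k'>0$ near $s=0$. On the rest of $\{s>0\}$, $k$ has a positive lower bound. If $a_0=0$, a large $\nu$ therefore gives strict positivity on $[0,\infty)$. If $a_0\ne0$, we take $\nu=\frac12$ and use Condition 1.4(4). In both cases continuity provides $\delta_0$.

The first inequality in (2.3) is where the acceleration of the gas enters. It plays the role of the sign conditions in [2, Lemma 4.1].

Fix $0<\delta\le\delta_0/4$ so small that
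$$
\beta_0:=\delta+\nu|k(-4\delta)|\le\frac{c_0}{4\nu},\tag{2.4}
$$
and put $r_0=r_se^{-\delta}$. Choose a smooth $\theta(s)\ge-4\delta$ with $0\le\theta'\le1$, equal to $s$ for $s\ge-3\delta$ and constant for $s\le-4\delta$. Replace $k,b,\alpha$ by their compositions with $\theta$. Choose also a smooth nonincreasing $\beta(s)$, equal to $\beta_0$ for $s\le-3\delta$ and to $0$ for $s\ge-2\delta$.

On $\mathcal C=\mathbb R\times S^2$ define
$$
P_0w=(\partial_s+\tfrac12)(kDw)+2\alpha ZDw+b\Delta_\omega w+\beta Dw .
$$
All derivatives of its coefficients are bounded. For some $c_1>0$ we have
$$
(j+\tfrac12)k'+\nu k+\beta\ge c_1\quad(0\le j\le m),\qquad \tfrac12b'+\nu b\ge c_1\qquad\text{on }\mathbb R.\tag{2.5}
$$

Finally, we multiply $Q$ and $f_\lambda$ by a cutoff that equals $1$ for $s\ge-\delta$ and $0$ for $s\le-2\delta$, and keep their names. A solution of
$$
P_0w+Q[w,\lambda]w=f_\lambda\quad\text{on }\mathcal C\tag{2.6}
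$$
then solves (2.1) in $\{r\ge r_0\}$.

## 3. The key estimate

We write $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\mathcal C)$ and $\|\cdot\|_l$ for the norm of $H^l(\mathcal C)$. In this section $c$ denotes a small positive constant. The multiplier is
$$
Gw=\partial_sw-\nu w=Dw-(\nu-\tfrac12)w .
$$

### 3.1. The $H^1$ estimate

**Lemma 3.1.** *For $w\in C_c^\infty(\mathcal C)$ and $0\le j\le m$,*
$$
\langle P_0w,Gw\rangle+j\int k'(Dw)^2\ge c\|w\|_1^2 .
$$

*Proof.* The adjoint of $\partial_s+\frac12$ is $-D$, and $D$ commutes with $G$. If $\alpha\not\equiv0$, then $G=D$, and $2\alpha(ZDw)Dw$ integrates to zero on each sphere. Integration by parts therefore gives
$$
\langle P_0w,Gw\rangle=\int(\tfrac12k'+\nu k+\beta)(Dw)^2+(\tfrac12b'+\nu b)|\nabla_\omega w|^2+\tfrac12(\nu-\tfrac12)(\beta+\beta')w^2 .\tag{3.1}
$$
For every $s_1$ we also have
$$
\int_{s>s_1}(Dw)^2=\int_{s>s_1}\big(w_s^2+\tfrac14w^2\big)+\tfrac12\int_{s=s_1}w^2 .\tag{3.2}
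$$
The function $\beta'$ is supported in $[-3\delta,-2\delta]$, and $\int|\beta'|\,ds=\beta_0$. By (3.2), the term containing $\beta'$ is at most $\nu\beta_0\int_{s>-3\delta}(Dw)^2$ in absolute value. It is absorbed by (2.3) and (2.4). The lemma now follows from (2.5) and (3.2). ∎

The same computation gives uniqueness on the physical part $\mathcal C_+=\{s\ge-\delta\}$, with no boundary condition.

**Lemma 3.2.** *Let $Q$ have the form (2.2), with $q^{ij}$ small in $W^{1,\infty}(\mathcal C_+)$ and $q^i,q$ small in $L^\infty(\mathcal C_+)$. If $w\in C^2\cap H^1(\mathcal C_+)$ solves $(P_0+Q)w=0$, then $w=0$.*

*Proof.* Multiply by $Gw$ and integrate over $\{-\delta<s<S\}$. Since $w\in H^1$, the terms at $s=S$ tend to zero along a sequence $S\to\infty$. The operator $P_0$ contributes the integrand of (3.1) with $\beta=0$, and the boundary term
$$
\int_{s=-\delta}\tfrac12|k|(Dw)^2-(\nu-\tfrac12)|k|\,wDw+\tfrac12b|\nabla_\omega w|^2\ \ge\int_{s=-\delta}\tfrac14|k|(Dw)^2+\tfrac12b|\nabla_\omega w|^2-\nu^2|k|w^2 .
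$$
By (2.4), $2\nu^2|k(-\delta)|\le c_0/2$, so (3.2) absorbs the last term. The contribution of $P_0$ is thus at least $c\mathcal N$, where
$$
\mathcal N=\|w\|_{H^1(\mathcal C_+)}^2+\int_{s=-\delta}\big(w^2+w_s^2+|\nabla_\omega w|^2\big).
$$
The fields $X_i$ are divergence free and commute with $\partial_s$, and
$$
q^{ij}X_iX_jw\,w_s=X_i(q^{ij}X_jw\,w_s)-\tfrac12\partial_s(q^{ij}X_iwX_jw)+O(|Xq^{ij}||Xw|^2).\tag{3.3}
$$
So the contribution of $Q$ is at most $\frac c2\mathcal N$ in absolute value. Hence $\mathcal N=0$. ∎

### 3.2. Higher order estimates and solvability

For $Q$ as in (2.2), let $\|Q\|_*$ be the supremum of the $H^m$ norms of its coefficients over all sets $(s_1,s_1+1)\times S^2$.

**Proposition 3.3.** *If $\|Q\|_*$ is small, $1\le l\le m$ and $f\in H^l(\mathcal C)$, then $(P_0+Q)w=f$ has a unique solution $w\in H^2(\mathcal C)$. It satisfies $\|w\|_{l+1}\le C\|f\|_l$.*

*Proof.* **Step 1.** Let $0\le l\le m$ and $w\in C_c^\infty(\mathcal C)$. The operator $\Lambda=(1-\Delta_\omega)^{1/2}$ commutes with $P_0$ and $G$. Put $w_j=\partial_s^j\Lambda^{l-j}w$, so that $\sum_{j=0}^l\|w_j\|_1^2\simeq\|w\|_{l+1}^2$. Leibniz' rule gives
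$$
\partial_s^j\Lambda^{l-j}P_0w=P_0w_j+jk'\partial_sw_j+R_j,\qquad R_0=0 .
$$
For $j\ge1$, $R_j$ is a combination, with bounded coefficients, of $\partial_s^i\Lambda^{l-j}w$ and $Z\partial_s^i\Lambda^{l-j}w$ with $i\le j$, and of $\Delta_\omega\partial_s^i\Lambda^{l-j}w$ with $i<j$. Hence
$$
\|R_j\|_0+\|w_j\|_0\le C\sum_{i<j}\|w_i\|_1\qquad(j\ge1).
$$
The functions $\partial_sw_j$, $Dw_j$ and $Gw_j$ differ by multiples of $w_j$. Lemma 3.1 therefore yields
$$
\langle\partial_s^j\Lambda^{l-j}P_0w,Gw_j\rangle\ge c\|w_j\|_1^2-C\sum_{i<j}\|w_i\|_1^2 .
$$
For a small $\mu>0$, define an equivalent inner product on $H^l$ by
$$
(f,g)_l=\sum_{j=0}^l\mu^j\langle\partial_s^j\Lambda^{l-j}f,\partial_s^j\Lambda^{l-j}g\rangle .
$$
Summing over $j$ gives $(P_0w,Gw)_l\ge c\|w\|_{l+1}^2$.

**Step 2.** The operator $\Lambda^2=1-X_1^2-X_2^2-X_3^2$ commutes with each $X_i$. So $(f,g)_l$ is a finite combination of terms $\langle X^If,X^Ig\rangle$ with $|I|\le l$. The Sobolev product rule on unit pieces of $\mathcal C$ applies because $m-1>3/2$, and it gives
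$$
\|X^IQw-q^{ij}X_iX_jX^Iw\|_0\le C\|Q\|_*\|w\|_{l+1}.
$$
Applying (3.3) to $X^Iw$, we obtain $|(Qw,Gw)_l|\le C\|Q\|_*\|w\|_{l+1}^2$. For $P=P_0+Q$ with $\|Q\|_*$ small, it follows that
$$
(Pw,Gw)_l\ge c\|w\|_{l+1}^2,\qquad w\in C_c^\infty(\mathcal C).\tag{3.4}
$$
The case $l=0$ extends to $H^2$ by density and proves uniqueness.

**Step 3.** We use Lions' form of the Lax–Milgram lemma [16]. Let $\Phi$ be a subspace of a Hilbert space $\mathcal H$. Let $\mathcal B$ be bilinear on $\mathcal H\times\Phi$, continuous in its first argument, with $\mathcal B(\chi,\chi)\ge c\|\chi\|^2$ on $\Phi$. Then every linear functional on $\Phi$ of norm at most $K$ equals $\mathcal B(w,\cdot)$ for some $w$ with $\|w\|\le K/c$.

Take $\mathcal H=H^{l+1}$, $\Phi=C_c^\infty$, and
$$
\mathcal B(w,\chi)=\langle Pw,TG\chi\rangle,\qquad T=\sum_{j=0}^l\mu^j(-\partial_s^2)^j(1-\Delta_\omega)^{l-j}.
$$
Coercivity is (3.4), and $|\langle f,TG\chi\rangle|\le C\|f\|_l\|\chi\|_{l+1}$. So there is $w$ with $\|w\|_{l+1}\le C\|f\|_l$ and $(\partial_s+\nu)T(Pw-f)=0$ in distributions.

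Now $Pw-f\in L^2$. Take the Fourier transform in $s$ and expand in spherical harmonics. The symbol of $(\partial_s+\nu)T$ never vanishes, so $Pw=f$. ∎

## 4. Proof of Theorem 3

**Step 1: existence.** The map $\lambda\mapsto f_\lambda$ is smooth into $H^m(\mathcal C)$, because of the factor $r^{-1/2}$, and $f_0=0$. For small $\lambda,\lambda_i$ and for $w,w_i$ small in $H^{m+1}$, the composition and product estimates give
$$
\begin{aligned}
\|Q[w,\lambda]\|_*&\le C(|\lambda|+\|w\|_{m+1}),\\
\|(Q[w_1,\lambda_1]-Q[w_2,\lambda_2])w\|_{m-1}&\le C(|\lambda_1-\lambda_2|+\|w_1-w_2\|_m)\|w\|_{m+1}.
\end{aligned}\tag{4.1}
$$
Consider the map $w\mapsto(P_0+Q[w,\lambda])^{-1}f_\lambda$. By Proposition 3.3 with $l=m$, it preserves a ball $\{\|w\|_{m+1}\le C_1|\lambda|\}$ when $\lambda$ is small. By (4.1) and the case $l=m-1$, it is a contraction in the $H^m$ metric, in which this ball is complete.

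The fixed point $w_\lambda$ solves (2.6). Put $\varphi^\lambda=\varphi_{\rm app}+r^{-1/2}w_\lambda$. Then (a) follows from the Sobolev embedding.

The same difference estimate shows that $w_\lambda$ is Lipschitz in $\lambda$ in $H^m$. Since $\|Qw_\lambda\|_{m-1}\le C|\lambda|^2$, we also have $w_\lambda=P_0^{-1}f_\lambda+O(|\lambda|^2)$ in $H^m$. This proves (b).

**Step 2: decay of a second solution.** Let $\varphi$ be as in (c). For large $r$ the equation is elliptic, so $\varphi$ is smooth there. With $\mathcal L=\operatorname{div}(A_{\mathbf p}(x,\nabla\varphi;\lambda)\nabla\,\cdot\,)$, differentiation gives $\mathcal L(\partial_i\varphi-V_i)=O(r^{-3})$.

If $\varepsilon_1$ and $\lambda$ are small, then $\mathcal Lr^{-3/4}\le-C^{-1}r^{-11/4}$ for large $r$. Since $\nabla\varphi\to V$, the maximum principle gives $\nabla\varphi-V=O(r^{-3/4})$.

The difference $v=\varphi-\varphi^\lambda$ solves
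$$
\operatorname{div}(\mathbf a\nabla v)=0,\qquad \mathbf a=\int_0^1A_{\mathbf p}(x,\nabla\varphi^\lambda+t\nabla v;\lambda)\,dt=\mathbf a_\infty+O(r^{-3/4}).\tag{4.2}
$$
Let $\tilde v$ be $v$ cut off near $r=r_0$. On $\mathbb R^3$ it satisfies $\operatorname{div}(\mathbf a_\infty\nabla\tilde v)=\operatorname{div}\mathbf F+f$. Here $f$ is bounded with compact support, and $|\mathbf F|\le Cr^{-3/4}|\nabla v|$ for large $r$.

By the Calderón–Zygmund inequality and Liouville's theorem, $\mathbf F\in L^q$ implies $\nabla\tilde v\in L^q$ for $q=2,3$. First, $\mathbf F=O(r^{-3/2})$ lies in $L^3$, so $\nabla v\in L^3$. Since $r^{-3/4}\in L^6$ at infinity, we get $\mathbf F\in L^2$ and hence $\nabla v\in L^2$.

By Hardy's inequality, $(v-v_\infty)/r\in L^2$ for some constant $v_\infty$. Thus $w=r^{1/2}(v-v_\infty)$ belongs to $H^1(\mathcal C_+)$.

**Step 3: uniqueness.** Let $\bar{\mathbf a}=A_{\mathbf p}(x,\nabla\bar\varphi;0)$. We have
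$$
|\mathbf a-\bar{\mathbf a}|+r|\nabla(\mathbf a-\bar{\mathbf a})|\le C(\varepsilon_1+|\lambda|).
$$
So (4.2) has the form required in Lemma 3.2, and $w=0$. ∎

## 5. Continuation through the supersonic region

### 5.1. A scaling that contains the Newtonian problem

Let $h=1+\rho^{\gamma-1}$ with $1<\gamma<5/3$, and put
$$
\sigma=\sqrt{(5-3\gamma)/2}\in(0,1).
$$
Define $\epsilon$ by $h_\infty^2=1+2\epsilon^2$, and choose the unit of length so that $M=\epsilon^2$. Replace $(\varphi,V)$ by $(\epsilon\varphi,\epsilon V)$, and set $\eta=(h^2-1)/(2\epsilon^2B^2)$. Then (1.3) becomes
$$
\begin{aligned}
&\partial_r\big(N[\Delta\varphi_r+aZ\varphi-2\epsilon r]\big)+\operatorname{div}_\omega\big(N[\nabla_\omega\varphi+a\varphi_rZ]\big)=0,\\
&2\Sigma(\eta-\eta_0)=2r+4\epsilon r\varphi_r-\Delta\varphi_r^2-2a\varphi_rZ\varphi-|\nabla_\omega\varphi|^2 ,
\end{aligned}\tag{5.1}
$$
where
$$
\Delta=r^2-2\epsilon^2r+a^2,\qquad \eta_0=\frac{1+|V|^2/2}{1+2\epsilon^2},\qquad B^2=\frac{1+2\epsilon^2}{1-\epsilon^2|V|^2}.
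$$
Up to a constant factor, $N=\eta^{1/(\gamma-1)}\Theta(\epsilon^2B^2\eta)$, with $\Theta$ smooth and positive. Formula (1.4) becomes
$$
\mathcal M^2=\frac{h(1+h)}{(\gamma-1)B^2\eta}\Big[\frac r\Sigma-\Big(1-\frac{2\epsilon^2r}\Sigma\Big)(\eta-\eta_0)\Big],\qquad h=\sqrt{1+2\epsilon^2B^2\eta}.\tag{5.2}
$$
These expressions are smooth in $(\epsilon,a,V)$ near $0$. For $\epsilon=a=0$ they are exactly (1.2) and its Mach number, with mass $1$, enthalpy $\eta$, and enthalpy $1$ at infinity.

### 5.2. A uniform estimate

In this subsection $\nabla$ is the covariant derivative of $S^2$. We use the unknowns
$$
\zeta=r^{-1/2}\nabla\varphi,\qquad \kappa=\sqrt{2r\eta},\qquad \mathbf U=(\zeta,\kappa).
$$
Thus $\kappa$ is comparable to the ratio of the sound speed to the free-fall speed. Using the sound speed as an unknown, so that the system stays symmetric as it tends to zero, is an idea of Makino, Ukai and Kawashima [17].

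**Proposition 5.1.** *For each integer $l\ge3$ there is $\varepsilon_2=\varepsilon_2(\gamma,l)>0$ with the following property. Let $0\le\epsilon\le\frac12$, $|V|\le1$, $|a|\le\epsilon^2$, $0<r_*<r_1$ and $r_*\ge\epsilon^2/2$. Suppose that Cauchy data for (5.1) on $r=r_1$ have negative radial velocity, $\kappa>0$, and*
$$
r_1+\|\kappa\|_{L^\infty}+(r_1/r_*)^{1/2}\|\nabla\mathbf U\|_{H^{l-1}(S^2)}\le\varepsilon_2 .\tag{5.3}
$$
*Then (5.1) has a solution $\varphi\in C^{l-1}(\{r_*\le r\le r_1\})$ with these data. It has $\kappa>0$, negative radial velocity and $\mathcal M>1$.*

*Proof.* **Step 1: Bernoulli's law.** Put
$$
\tau=\log(r_1/r),\qquad z=\epsilon r^{-1/2}\in[0,\sqrt2],\qquad \hat a=a/\epsilon^2\in[-1,1],
$$
with $\hat a=0$ if $\epsilon=0$. Put also
$$
p=r^{1/2}\varphi_r,\quad \hat\Delta=1-2z^2+\hat a^2z^4,\quad \hat\Sigma=1+\hat a^2z^4\omega_3^2,\quad e=\hat\Sigma(\tfrac12\kappa^2-\eta_0r).
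$$
With $y=2z-\hat az^2Z\cdot\zeta$ and $n=2-|\zeta|^2-2e$, the second line of (5.1) reads $\hat\Delta p^2-2yp=n$. The radial velocity is a negative multiple of $W=y-\hat\Delta p$. On the branch $W>0$,
$$
W=\sqrt{y^2+\hat\Delta n},\qquad p=-\frac n{W+y}.
$$
At $(\zeta,e)=0$ we have $W^2=2+2\hat a^2z^4$. So $p$ and $W$ are smooth functions of $(\omega,\zeta,e,z,\hat a)$ for small $(\zeta,e)$, even where $\hat\Delta=0$.

Let $Y=\partial_\zeta p$ and $H=\partial_\zeta^2p$. Implicit differentiation gives
$$
p_e=\frac1W,\qquad W_e=-\frac{\hat\Delta}W,\qquad W_\zeta=-W^2Y_e,\qquad WY=\zeta+\hat az^2pZ,
$$
$$
WH=I+\hat az^2(Z\otimes Y+Y\otimes Z)+\hat\Delta\,Y\otimes Y .
$$
At $(\zeta,e)=0$ the last matrix equals $I-\frac{\hat a^2z^4}{1+\hat a^2z^4}Z\otimes Z\ge\frac15I$. Hence $H$ is uniformly positive for small $(\zeta,e)$.

**Step 2: a symmetric system.** The definitions of $\zeta$ and $p$, and the first line of (5.1), give
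$$
\partial_\tau\zeta+\nabla p=\tfrac12\zeta,\qquad \partial_\tau(NW)+\operatorname{div}(NWY)=\tfrac32NW .\tag{5.4}
$$
Let $\mathcal D=\partial_\tau+\nabla_Y$. The tensor $\nabla\zeta$ is symmetric, and $p$ depends explicitly on $\omega$ only through $\hat az^2Z\cdot\zeta$. So the first equation becomes
$$
\mathcal D\zeta+\frac{\hat\Sigma\kappa}W\nabla\kappa=\tfrac12\zeta+F_1 ,\tag{5.5}
$$
where $F_1$ is $z^2$ times a smooth function of $(\omega,\mathbf U,z,r)$ that vanishes at $(\mathbf U,r)=0$.

The second equation is $\mathcal D\log N+\mathcal D\log W+\operatorname{div}Y=\frac32$. Since $\epsilon^2\eta=z^2\kappa^2/2$, the function $\vartheta=d\log N/d\log\eta$ is smooth in $(z,\kappa)$ and equals $\frac1{\gamma-1}+O(z^2\kappa^2)$. Step 1 and (5.5) give
$$
\begin{aligned}
\mathcal D\log N&=\vartheta\,(2\kappa^{-1}\mathcal D\kappa+1),\\
\mathcal D\log W&=\hat\Sigma\kappa\,Y_e\cdot\nabla\kappa-\hat\Sigma\hat\Delta W^{-2}\kappa\,\mathcal D\kappa+O(|\zeta|+z+r),\\
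\operatorname{div}Y&=H:\nabla\zeta+\hat\Sigma\kappa\,Y_e\cdot\nabla\kappa+O(z).
\end{aligned}
$$
The remainders are smooth and contain no derivatives of $\mathbf U$. With $\Gamma=2\vartheta-\hat\Sigma\hat\Delta\kappa^2/W^2$, which is positive for small $\kappa$, we obtain
$$
\mathcal D\kappa+\frac{2\hat\Sigma\kappa^2}\Gamma Y_e\cdot\nabla\kappa+\frac\kappa\Gamma H:\nabla\zeta=\kappa\Big(-\frac{\sigma^2}2+F_2\Big).\tag{5.6}
$$
Here $F_2$ is smooth and vanishes at $(\mathbf U,z,r)=0$.

The matrix $S=\operatorname{diag}(H,\hat\Sigma\Gamma/W)$ symmetrizes (5.5)–(5.6), and it is uniformly positive for small $(\mathbf U,r)$. By the theory of symmetric hyperbolic systems [13], the solution exists in $H^l(S^2)$ as long as it remains small in that space.

**Step 3: energy estimate.** Define
$$
E^2=\sum_{j=1}^l\int_{S^2}S\nabla^j\mathbf U\cdot\nabla^j\mathbf U,\qquad \varpi=E+\|\kappa\|_{L^\infty}+z+r .
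$$
The sphere has no nonzero parallel vector field, so $E\simeq\|\zeta\|_{H^l}+\|\nabla\kappa\|_{H^{l-1}}$.

At $z=0$ all coefficients are built from $\mathbf U$, $r$ and the metric alone. Their explicit covariant derivatives in $\omega$ are therefore $O(z)$. We also have the following bounds.

- The coefficients of $\nabla\mathbf U$ in (5.5)–(5.6) are $O(|\mathbf U|+z)$.
- The total derivatives $\partial_\tau S$ and $\nabla S$ are $O(\varpi)$.
- For $\mathbf F=(F_1,\kappa F_2)$, we have $\partial_{\mathbf U}\mathbf F=O(|\mathbf U|+z+r)$, and the explicit $\omega$-derivatives of $\mathbf F$ are $O(z(|\mathbf U|+r))$.

Apply $\nabla^j$ for $1\le j\le l$. The commutators, including the curvature terms, are $O(\varpi E)$ in $L^2$. Since $S$ is block diagonal, $S\operatorname{diag}(\frac12,-\frac{\sigma^2}2)\le\frac12S$. Therefore
$$
\frac{dE}{d\tau}\le(\tfrac12+C\varpi)E+Cz\,(\|\kappa\|_{L^\infty}+r).\tag{5.7}
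$$
Moreover, (5.6) is a transport equation for $\kappa$ with right side $\kappa(-\sigma^2/2+O(\varpi))$.

Suppose that $\int_0^\tau\varpi\le4$ and that $E+\|\kappa\|_{L^\infty}$ stays below a fixed small constant on $[0,\tau]$. Recall that $r=r_1e^{-\tau}$ and that $e^{-\tau/2}z$ is constant. Gronwall's inequality and (5.3) give
$$
0<\kappa\le C\varepsilon_2e^{-\sigma^2\tau/2},\qquad E\le Ce^{\tau/2}E(0)+C\varepsilon_2z\le C\varepsilon_2\big((r_*/r)^{1/2}+z\big).
$$
Since $\int_0^\tau z\le2\sqrt2$, it follows that $\int_0^\tau\varpi\le2\sqrt2+C\varepsilon_2$. For small $\varepsilon_2$ both assumptions are improved, so the solution reaches $r=r_*$.

**Step 4: recovery of the potential.** If $\zeta$ is not assumed closed, (5.5) reads $\partial_\tau\zeta+dp+\iota_Yd\zeta=\frac12\zeta$. So $d\zeta$ solves a homogeneous transport equation and remains zero.

Because $\kappa>0$, Step 2 can now be reversed, which gives (5.4). Integrating $\varphi_r=r^{-1/2}p$ from $r_1$ produces the solution. Finally, (5.2) gives $\mathcal M^2\ge C^{-1}\kappa^{-2}>1$. ∎

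## 6. Proofs of Theorems 1 and 2

Throughout this section, $l=\ell+1$ and $m=l+3$.

### 6.1. Existence in Theorem 1 and in Theorem 2(ii)

**Step 1.** Divide (5.1) by $r^2$ and regard it as (1.8), with independent parameters $\lambda=(\epsilon,a,V)$. Let $\bar\varphi$ be Bondi's flow. Up to a constant factor, the linearization has
$$
a_0=0,\qquad b=\bar\rho,\qquad k=\bar\rho(1-\bar{\mathcal M}^2).
$$
Condition 1.4 holds by Lemma 1.1, so Theorem 3 gives $\varphi^\lambda$ on $\{r\ge r_0\}$.

**Step 2.** Fix any $r_1\in(0,r_0)$. On $[r_1,r_0]$ we have $k<0<b$. Near $\bar\varphi$ the equation is thus a quasilinear wave equation on $S^2$, with $-r$ as time. By Theorem 3(b), its Cauchy data on $r=r_0$ are Lipschitz in $\lambda$ in $H^{l+2}\times H^{l+1}$.

We apply the stability of classical solutions on a fixed time interval [13]. For small $\lambda$, it extends $\varphi^\lambda$ to $r=r_1$, with $(\varphi^\lambda,\varphi^\lambda_r)$ Lipschitz in $\lambda$ in $C([r_1,r_0];H^{l+1}\times H^l)$. The spheres are noncharacteristic, so the derivatives match and the extension is $C^\ell$.

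On $\{r\ge r_1\}$, the difference $\mathcal M^2-\bar{\mathcal M}^2$ is $O(|\lambda|)$ uniformly, and also in $C^1$ on bounded sets. Lemma 1.1(2) and the implicit function theorem give the sonic surface, with $\|\mathfrak f-r_s\|_{C^1}\le C|\lambda|$. The radial velocity is negative for $r_1\le r\le r_s$.

**Step 3.** By Lemma 1.1(3), we may fix $r_1$, depending only on $\gamma$ and $\ell$, so that $r_1+\bar\kappa(r_1)\le\varepsilon_2/4$. For $\lambda=(\epsilon,0,0)$ the solution is radial, by Theorem 3(c) and uniqueness for the wave equation. The Lipschitz dependence of Step 2 then gives
$$
\|\nabla\mathbf U\|_{H^{l-1}(S^2)}\le C(|a|+|V|)\quad\text{on }r=r_1 .
$$
Hence (5.3) holds when $|\lambda|$ and $r_*^{-1/2}(|a|+|V|)$ are small.

For Theorem 1 take $\epsilon=a=0$. If $r_*<r_1$, apply Proposition 5.1; otherwise restrict the solution of Step 2.

For Theorem 2(ii) take $r_*=\epsilon^2/2$. Here $\epsilon\simeq c_\infty$ and $|a|\le\epsilon^2$, and the scaled velocity satisfies $|V|\le C\varepsilon_0\epsilon$. So $r_*^{-1/2}(|a|+|V|)\le C\varepsilon_0$, and Proposition 5.1 applies. ∎

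### 6.2. Proof of (1.6)

Take $\epsilon=a=0$. Rescale the Newtonian problem so that $r_s=1$ and $\bar\rho=\bar c=U=1$ at $r=1$. Then $M=2$, and Bernoulli's law gives $c_\infty=\sigma$.

The equation depends on $V$ only through $|V|^2$, so the term $\psi_\lambda$ of Theorem 3(b) solves the linearized equation. By Theorem 3(c), rotating $V$ rotates the flow. Therefore $\psi_\lambda=R(r)\,V\cdot\omega$ up to a constant, where $R\in C^2$ and
$$
\big(r^2\bar\rho(1-\bar{\mathcal M}^2)R'\big)'=2\bar\rho R,\qquad R'(\infty)=1 .\tag{6.1}
$$

On $r=1$ write $\varphi_r=-1+\chi$. Bernoulli's law gives
$$
\rho=\big(1+(\gamma-1)\upsilon\big)^{1/(\gamma-1)},\qquad \upsilon=\chi+\tfrac12\big(|V|^2-\chi^2-|\nabla_\omega\varphi|^2\big).
$$
The first-order terms cancel in the mass flux, and
$$
-\rho\varphi_r=1+\tfrac12\big(|V|^2-(\gamma+1)\chi^2-|\nabla_\omega\varphi|^2\big)+O(|V|^3).
$$
Averaging over the sphere, we find
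$$
\frac{\dot m}{\dot m_0}=1+\frac{|V|^2}2\Big(1-\frac{(\gamma+1)R'(1)^2+2R(1)^2}3\Big)+O(|V|^3).
$$
By Lemma A.1, $R'(1)=R(1)/\sigma$. Also $|V|=\sigma\mathcal M_\infty$ and $\gamma+1+2\sigma^2=\frac43(2+\sigma^2)$. Hence
$$
K_\gamma=\frac{5-3\gamma}4\Big(1-\frac{4(2+\sigma^2)}{9\sigma^2}R(1)^2\Big).
$$
By Lemma A.1 again, the last factor lies in $[\frac{19}{100},1)$. This proves (1.6). ∎

### 6.3. Proof of Theorem 2(i)

Take $\lambda=(a,V)$ in (1.3), and let $\bar\varphi$ be Michel's flow. Using $d\log N/d\log h=c^{-2}-1$ and (1.5), we find $a_0=0$, $b=\bar N$ and
$$
k=\bar N\Big(1-\frac{2M}r-(\bar c^{-2}-1)U^2\Big)=\bar N\,\frac{h_\infty^2}{\bar h^2}\,(1-\bar{\mathcal M}^2).
$$
So Condition 1.4 holds. Theorem 3 and Step 2 of §6.1, with $r_1=M/2$, give the solution.

Now let $V=0$. Uniqueness gives $Z\varphi=0$. For axisymmetric functions, (1.3) depends only on $a^2$. So $\nabla\varphi$ is even in $a$, and Theorem 3(b) gives $\nabla(\varphi-\bar\varphi)=O(a^2)$ on $r=r_s$. We have $\dot m=B\int_{S^2}N(h)\,\mathsf w\,d\omega$, where $\mathsf w=2Mr-\Delta\varphi_r>0$ satisfies
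$$
\mathsf w^2=4M^2r^2+\Delta\big(2Mr-|\nabla_\omega\varphi|^2-\Sigma(h^2/B^2-1)\big).
$$
For Michel's flow at $r=r_s$,
$$
\frac{h^2}{B^2}=1+3c^2,\qquad \frac{2M}r=\frac{4c^2}{1+3c^2},\qquad \mathsf w=r^2c .
$$
Regard $\mathsf w$ as a function of $h$ and $a^2$; the term $|\nabla_\omega\varphi|^2$ is $O(a^4)$. At the above values $\partial_h(N\mathsf w)=0$. The spherical mean of $\partial\mathsf w^2/\partial(a^2)$ is
$$
2Mr-3c^2r^2-c^2\Delta=-4Mrc^2 .
$$
Dividing by $2\mathsf w^2$ gives (1.7). ∎

### 6.4. Proof of Theorem 2(iii)

Fix $|a|<M$ and $|V|<1$. Take $\lambda=c^{-2}-1$, so that $N$ is a constant multiple of $(h/B)^\lambda$. For $\lambda=0$ the equation is
$$
\partial_r(\Delta\varphi_r)+2aZ\varphi_r+\Delta_\omega\varphi=2M .
$$
With $f=V\cdot\omega$, it has the solution of [21],
$$
\bar\varphi=2M\log(r-r_-)+(r-M)f+aZf .
$$

We must check that $\bar h^2>0$. A direct calculation gives
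$$
\big((r-M)^2+a^2\big)f^2+2afZ\bar\varphi+|\nabla_\omega\bar\varphi|^2=|V|^2\big((r-M)^2+a^2\omega_3^2\big).
$$
Substituting this in (1.3), we obtain
$$
\frac{\Sigma\bar h^2}{B^2}=\Big[\Sigma-|V|^2\big((r-M)^2+a^2\omega_3^2\big)\Big]+2Mr+\big[M^2f^2+4Mr_+f\big]+\frac{4M}{r-r_-}\big[M(r+r_+)-aZ\bar\varphi\big].
$$
For $r\ge r_+$ we have $|f|\le1$ and $|Z\bar\varphi|\le r$. The three brackets are therefore at least $2Mr-M^2$, $M^2-4Mr_+$ and $Mr_+$, respectively. Hence
$$
\frac{\Sigma\bar h^2}{B^2}\ge4M(r-r_+)+\frac{4M^2r_+}{r-r_-}>0 .
$$

Also $\bar h\to h_\infty$ at infinity. On $r=r_+$ the radial velocity has the sign of $aZ\bar\varphi-2Mr_+$, which is negative. Choose $\underline r\in(M,r_+)$ so close to $r_+$ that $\bar h>0$ and the radial velocity is negative for $\underline r\le r\le r_+$.

Condition 1.4 now holds with $a_0=a$, $b=1$, $r_s=r_+$ and $k=\Delta/r^2$, since $dk/dr=2(Mr-a^2)/r^3>0$. Theorem 3 gives a solution on $\{r\ge r_0\}$, and we set $r_*=r_0$.

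By (1.4), $1-\bar{\mathcal M}^2=(1-2Mr/\Sigma)\bar h^2/B^2$. This tends to $1-|V|^2>0$ at infinity. On each ray in $\{r\ge r_0\}$ it has exactly one zero, which is simple and lies at $r=M+\sqrt{M^2-a^2\omega_3^2}\ge r_+$. The sonic surface for small $\lambda$ now follows from Theorem 3(a) and the implicit function theorem. ∎

## Appendix A. A bound for the dipole mode

We use the units of §6.2 and drop the bars. The letters introduced below are local to this appendix.

**Lemma A.1.** *If $R\in C^2([1,\infty))$ solves (6.1), then*
$$
R'(1)=\frac{R(1)}\sigma,\qquad 0<R(1)\le\frac{27\,\sigma}{20\sqrt{2+\sigma^2}}.
$$

*Proof.* **Step 1: the background.** A dot denotes the derivative in $t=\log r$. Put
$$
y=-\dot\rho/\rho>0,\qquad \mu=\mathcal M^2=r^{-4}\rho^{-\gamma-1},\qquad g=\frac2{rc^2},\qquad L=4-(\gamma+1)y .
$$
Then $\dot\mu=-L\mu$ and $\dot g=-g(1-(\gamma-1)y)$. Differentiating Bernoulli's law gives $g=2\mu+(1-\mu)y$. A second differentiation gives
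$$
(1-\mu)\dot y=\mu\,q(y)-(1-\mu)y\big(1-(\gamma-1)y\big),\qquad q(y)=(\gamma+1)y^2-8y+6 .\tag{A.1}
$$
At $r=1$ we have $q=0$, so $L^2=10-6\gamma=4\sigma^2$. Lemma 1.1(2) selects $L=2\sigma$, that is, $y=3/(2+\sigma)\in(1,\frac32)$. Evaluating (6.1) at $r=1$ gives $R'(1)=R(1)/\sigma$.

The right side of (A.1) is negative at $y=\frac32$. Hence $y<\frac32$ for all $r\ge1$.

Next let $J=\frac{\mu(1-y)}{(1-\mu)y}$, which is negative for $r$ slightly larger than $1$. Wherever $y<1$,
$$
(1-y)\frac{\dot J}J=\big[2-\gamma+(1-y)(\gamma-1-L)\big]-J\Big[Ly+\frac{q}{1-y}\Big].
$$
The first bracket is less than $2-\gamma$, because $L>3-\gamma>\gamma-1$. The second bracket equals
$$
9-3\gamma+\frac{\gamma-1}{1-y}+(1-y)\big(2\gamma-2+(\gamma+1)y\big)>9-3\gamma .
$$
Thus $J$ never reaches $(2-\gamma)/(9-3\gamma)$. Since $\gamma<5/3$, we conclude that
$$
J<\frac{2-\gamma}{3\gamma-1}\qquad\text{for }r>1.\tag{A.2}
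$$

**Step 2: comparison.** Let $\mathsf k=r^2\rho(1-\mu)$, so that $\mathsf kR'=2\int_1^r\rho R$. If $R(1)=0$, Gronwall's inequality gives $R\equiv0$. If $R(1)<0$, then $R'<0$ throughout. Both contradict $R'(\infty)=1$. So $R(1)>0$, and then $R>0$ everywhere.

For $R_0=r/c$, Step 1 gives
$$
\frac{(\mathsf kR_0')'}{\rho R_0}-2=(3\gamma-1)\mu(1-y)-(1-\mu)y\Big(2-\gamma+\frac{\gamma-1}2\sigma^2y\Big),
$$
which is negative by (A.2). The Wronskian $\mathsf k(R'R_0-RR_0')$ therefore increases from the value $0$ at $r=1$. Hence
$$
R\ge R(1)\,r/c .\tag{A.3}
$$

**Step 3: an integral identity.** From (6.1) and $(2-y)(1-\mu)=2-g$ we get
$$
\frac d{dt}\Big[(1-\mu)R'+(2-g)\frac Rr\Big]=(g-\dot g)\frac Rr .
$$
The bracket vanishes at $r=1$ and tends to $3$ at infinity. Also $g-\dot g=g(2-(\gamma-1)y)>0$. Insert (A.3) and $g=2e^{-t}c^{-2}$, and integrate by parts:
$$
\frac3{R(1)}\ge\int_0^\infty\frac{g-\dot g}c\,dt=\frac43+\frac83\int_0^\infty e^{-t}c^{-3}\,dt .
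$$
Put $\sigma_1^2=(\gamma+1)/2=(4-\sigma^2)/3$. Bernoulli's law gives $c^2\le\sigma^2+(\sigma_1^2-\sigma^2)e^{-t}$. So the last integral is at least $2/(\sigma\sigma_1(\sigma+\sigma_1))$, and
$$
\frac{3\sigma}{R(1)}\ge\frac{4\sigma}3+\frac{16}{3\sigma_1(\sigma+\sigma_1)} .\tag{A.4}
$$
It remains to bound the right side below by $\frac{20}9\sqrt{2+\sigma^2}$.

If $\sigma\le\frac12$, use $\sigma_1(\sigma+\sigma_1)\le\frac43(1+\sigma)$. The right side of (A.4) is then at least
$$
\frac{4\sigma}3+\frac4{1+\sigma}\ge\frac{10}3\ge\frac{20}9\sqrt{2+\sigma^2}.
$$

If $\sigma\ge\frac12$, use $\sigma_1(\sigma+\sigma_1)\le\frac12\sigma^2+\frac32\sigma_1^2=2$. The right side of (A.4) is then at least $\frac43(2+\sigma)$. This suffices, because
$$
9(2+\sigma)^2-25(2+\sigma^2)=2(2\sigma-1)(7-4\sigma)\ge0 .\qquad∎
$$
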